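# Finite-time blowup from smooth data for the two-dimensional viscous Oldroyd-B system with slip

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct smooth solutions of the incompressible viscous Oldroyd-B system on $\mathbb T^2$ that blow up in finite time. There is no forcing and no boundary, and the conformation tensor is positive definite. The result holds for all positive Reynolds and Weissenberg numbers, every coupling constant, and every slip parameter with $0<|\alpha|<1$.

## 1. Introduction

We study the incompressible Oldroyd-B system in the form used in [2, 9, 23, 24]:

$$
\begin{aligned}
&\mathrm{Re}\,(\partial_tu+u\cdot\nabla u)-(1-\omega)\Delta u+\nabla\mathfrak p=\operatorname{div}\tau,\qquad \operatorname{div}u=0,\\
&\mathrm{We}\,\big(\partial_t\tau+u\cdot\nabla\tau+\tau\mathcal W-\mathcal W\tau-\alpha(D\tau+\tau D)\big)+\tau=2\omega D .
\end{aligned}\tag{1.1}
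$$

Here $D$ and $\mathcal W$ are the symmetric and skew parts of $\nabla u=(\partial_ju_i)$, and $\alpha\in[-1,1]$. The case $0<|\alpha|<1$ is also called the Johnson–Segalman model. A stress is physically admissible if the conformation tensor $I+\alpha\mathrm{We}\,\tau/\omega$ is positive definite.

**Known results.** Guillopé and Saut [9] proved local existence, and global existence for small data and small $\omega$. Chemin and Masmoudi [2] developed the theory in critical spaces. In that setting the smallness of $\omega$ was removed in [24] and, for the compressible system, by Zi [23].

For large data the main results are:

- global existence for shear flows [10];
- global weak solutions when $\alpha=0$ [16];
- continuation criteria [2, 14, 15, 19];
- global regularity in two dimensions for models with added stress diffusion [4, 7].

Singularities are known for compressible variants [12, 20] and for explicit solutions of infinite energy [21]. To my knowledge, it was not known for any $\alpha$ whether all smooth two-dimensional solutions of (1.1) with finite energy are global. We show that they are not.

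**Theorem 1.** *Let $0<|\alpha|<1$, $\mathrm{Re},\mathrm{We}>0$ and $0<\omega<1$. There are $T>0$ and a solution $(u,\tau)\in C^\infty([0,T)\times\mathbb T^2)$ of (1.1), with positive definite conformation tensor, such that*

$$\limsup_{t\uparrow T}\,(T-t)\|\tau(t)\|_{L^\infty}=\infty .$$

*Given $k$ and $\delta>0$, one can arrange that $T+\|u(0)\|_{C^k}+\|\nabla\tau(0)\|_{C^k}<\delta$.*

The data are thus a small smooth perturbation of a fluid at rest under a large constant stress. Trivial extension gives the same result on $\mathbb T^3$. The values $\alpha=0$ and $\alpha=\pm1$, which include the upper-convected model, are **not** covered. At $\alpha=\pm1$ the instability we use is absent for admissible stresses, and at $\alpha=0$ our amplification mechanism is absent.

**Method.** A large anisotropic stress is unstable to thin shear layers, at a rate independent of their thickness; compare [13, 17]. Section 3 shows that four nested layers can multiply the stress by an arbitrarily large factor and then come to rest. Section 4 inserts a layer into an exact solution, with a thickness that is a *fixed* power of the previous length scale. In Section 5 the amplified stress grows the next four layers from seeds so small that the initial data converge in $C^\infty$.

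Cascades of layers are due to Córdoba and Martínez-Zoroa [5]; see also [1]. Seeding every layer in the data and correcting to exact unforced solutions appears in [18, 22, 6]. Beating an instability by a high-order approximation follows Grenier [8]. The new ingredients are the amplifier and the insertion of a fully nonlinear layer.

Throughout, $c,C>0$ depend only on the parameters in (1.1). Other dependence is indicated.

## 2. Layers

Put $a=|\alpha|$, $b=\sqrt{1-a^2}$, $\rho=\mathrm{Re}/(1-\omega)$, $\kappa=1/\mathrm{We}$ and $G=\kappa\omega/(1-\omega)$. For $z\in\mathbb C$ let

$$[z]=\begin{pmatrix}\Re z&\Im z\\ \Im z&-\Re z\end{pmatrix},$$

and let $\mathsf Jv=v^\perp$ be rotation by $\pi/2$. Write

$$A=\nabla u=[d]+\tfrac12\Omega\mathsf J,\qquad \frac{\tau}{1-\omega}=\frac{Q-G}{\alpha}I+[z],\qquad S=(z,Q).$$

With a dot for the material derivative, (1.1) becomes

$$\rho\dot u=\operatorname{div}\Sigma,\qquad \Sigma=\Pi I+[2d+z],\qquad \operatorname{div}u=0,\tag{2.1}$$

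$$\dot S=\mathcal R(A)S-\kappa(z,Q-G),\qquad \mathcal R(A)S=\big(i\Omega z+2Qd,\ 2a^2\Re(z\bar d)\big).\tag{2.2}$$

We give $\Pi$ mean zero. Admissibility means $Q>a|z|$. It is preserved in time, because

$$\mathfrak d:=Q^2-a^2|z|^2\quad\text{satisfies}\quad \dot{\mathfrak d}=2\kappa(GQ-\mathfrak d).\tag{2.3}$$

A *history* is a function $V(t)=(A,S,\Pi)$ with $\operatorname{tr}A=0$ that satisfies (2.2). A *material vector* is a nonzero solution $\ell=|\ell|e^{i\varphi}$ of $\dot\ell=A\ell$. In the frame of $\ell$, define

$$ze^{-2i\varphi}=z_1+iz_2,\qquad 2de^{-2i\varphi}=\sigma/a+ig/b,$$

$$Y=(p,q,r)=(z_1-Q,\ bz_2,\ Q/a-az_1),\qquad s=g+q.$$

Then

$$\sigma=2a\tfrac d{dt}\log|\ell|,\quad 2\dot\varphi=\tfrac gb+\Omega,\quad s=\frac{b\,\ell\cdot\Sigma\ell^\perp}{|\ell|^2},\quad r^2-p^2-q^2=\tfrac{b^2}{a^2}\mathfrak d,$$

and (2.2) is equivalent to the *layer equation*

$$
\begin{aligned}
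\dot p&=(s-q)q+\sigma r-\kappa(p+G),\\
\dot q&=-(s-q)p-\kappa q,\\
\dot r&=\sigma p-\kappa(r-G/a).
\end{aligned}\tag{2.4}
$$

Conversely, prescribe $\ell(t)$ and the traction $\Sigma\ell^\perp$. They determine $\sigma$ and $s$, and each solution of (2.4) determines one history with this material vector and this traction. A second material vector of that history is

$$\ell^\perp/|\ell|^2+\Gamma\ell,\qquad \dot\Gamma=g/(b|\ell|^2).\tag{2.5}$$

A history $V$ with the same $\ell$ and traction as an *ambient* history $\bar V$ is called a *layer in $\bar V$ along $\ell$*. From now on bars denote ambient quantities. We have $|V-\bar V|\asymp|Y-\bar Y|$ and

$$A-\bar A=-\frac{q-\bar q}{b|\ell|^2}\,\ell\otimes\ell^\perp,\qquad (\Pi-Q)-(\bar\Pi-\bar Q)=p-\bar p.\tag{2.6}$$

The difference $(\delta_p,\delta_q,\delta_r)=Y-Y'$ of two solutions of (2.4) satisfies

$$
\begin{aligned}
\dot\delta_p+\kappa\delta_p&=(g-q')\delta_q+\sigma\delta_r,\\
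\dot\delta_q+\kappa\delta_q&=p\delta_q-g'\delta_p,\\
\dot\delta_r+\kappa\delta_r&=\sigma\delta_p.
\end{aligned}\tag{2.7}
$$

This has two consequences. If $p\le-c$ and $|\bar p|\le C$, the layer is *locked*:

$$\tfrac d{dt}|q-\bar q|\le-|p|\,\big(|q-\bar q|-C'|\bar g|\big).\tag{2.8}$$

Also, for $0<\delta\le1$, solutions of the linearization of (2.4) grow in the norm $(\delta_q^2+\delta^2\delta_p^2+\delta^2\delta_r^2)^{1/2}$ at a rate of at most

$$p_++\delta|q|+|g|/\delta+|\sigma|.\tag{2.9}$$

## 3. A four-layer amplifier

In this section $\kappa=0$ and $Q=a|z|$, which is the limit of large stress. Writing $p+iq=re^{i\psi}$, we get

$$\tfrac d{dt}\log r=\sigma\cos\psi,\qquad \dot\psi=(r-\sigma)\sin\psi-s.\tag{3.1}$$

Let $\phi=\frac12\arg z-\varphi$ be the angle from $\ell$ to the stress axis, and let $\nu=\sqrt{(1-a)/(1+a)}$. Then

$$p=|z|(\cos2\phi-a),\qquad \tan\phi=\nu\tan(\psi/2).$$

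Let $\mathcal H_0$ be the constant history with $A=0$ and $z=1$. Set

$$p_*=\frac{1-a^2}{2+a},\qquad\text{so that}\qquad 2p_*>1-a.\tag{3.2}$$

**Proposition 2.** *There are $c_0,C>0$ such that for every $K$ there are histories $\mathcal H_1,\dots,\mathcal H_4$ on $\mathbb R$, with $\mathcal H_j$ a layer in $\mathcal H_{j-1}$ along some $\ell_j$, having these properties.*

1. *As $t\to-\infty$, $\mathcal H_j\to\mathcal H_0$ exponentially and $p_j\to p_j^-\in[p_*,1-a]$.*
2. *$\int|\sigma_j|\le C$ for $j\le3$, and $\int(\sigma_4)_+\le C$.*
3. *As $t\to+\infty$, $A_j\to0$, and eventually $p_j\le-c_0$ and $r_4\ge K$.*

The third layer will shear for a long time, until the second stops it. This shear shortens $\ell_4$, which makes $r_4$ large.

*Proof.* We use three facts.

*Unstable solutions.* Suppose the ambient history tends exponentially to $\mathcal H_0$ at $-\infty$, and $\bar p\to p^->0$. The limiting linearization has eigenvalues $p^-,0,0$. By the unstable manifold theorem, the solutions approaching $\bar Y$ exponentially form a family $Y[\mu]$, $\mu\in\mathbb R$, with $e^{-p^-t}(q-\bar q)\to\mu$. The family is smooth in $\mu$ and continuous in the parameters of the ambient history.

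*Flips.* Suppose the ambient history is constant, with $\bar A=0$ and $\bar\psi=\psi_0\in(0,\pi/2)$. For $\mu>0$, $r$ is constant, $\psi$ increases from $\psi_0$ to $\pi-\psi_0$, and $g=-\dot\psi$.

*Trapping.* When $p<0$ we have $\dot q=(s-q)|p|$. So the conditions $p<0$ and $|q|\le s_1$ persist as long as $|s|\le s_1<r$.

**Step 1: the first layer.** Let $\mathcal H_1$ be the flip with $\psi_0=\pi/3$. It has $p_1^-=p_*$. Choose axes with $\ell_1=(1,0)$, so that the velocity gradient is $-(\dot\psi_1/b)\,e_1\otimes e_2$. Consider the material vector $\ell_*=(\cot\varphi,1)$ given by

$$\nu\cot\varphi=\frac{1+\sqrt3\nu^2}{\sqrt3-1}+\frac{2\pi/3-\psi_1}{1+a}.$$

The constant is chosen so that $\tan\phi\to\nu$ at $+\infty$, that is, $\bar\psi\to\pi/2$.

We claim that $\nu\cot\varphi>\cot(\psi_1/2)$. At $\psi_1=2\pi/3$ this is clear. At $\psi_1=\pi/3$ it follows from $1/(\sqrt3-1)+\pi/6>\sqrt3$. Convexity of the cotangent gives it in between.

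Thus $\ell_*$ always lies strictly between $\ell_1$ and the stress axis. Its length decreases. In its frame, therefore,

$$0<\bar\psi<\pi,\qquad \sigma<0,\qquad \bar p(-\infty)>p_*.\tag{3.3}$$

The same holds for nearby material vectors. Let $s_*$ be the common limit of $s$ and $\bar r$ at $+\infty$.

**Step 2: weak and strong layers along $\ell_*$.** The derivative $(\xi_1,\xi_2)$ of $(\log r,\psi)[\mu]$ at $\mu=0$ solves

$$\dot\xi_1=-\sigma\sin\bar\psi\,\xi_2,\qquad \dot\xi_2=\bar r\sin\bar\psi\,\xi_1+(\bar r-\sigma)\cos\bar\psi\,\xi_2.$$

Both components are positive near $-\infty$, and they stay positive by (3.3). At $+\infty$ the matrix tends exponentially to a nilpotent one. So the propagator is $O(1+t)$, $\xi_1\to\xi_1^+\in(0,\infty)$, and $\xi_2\to\infty$.

Up to time $t_\mu=|\mu|^{-1/5}$, the error of linearization is $O(\mu^2t_\mu^4)=o(\mu)$. Also $\int_{t_\mu}^\infty|\sigma|=o(\mu)$. Hence

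$$\log r[\mu](+\infty)=\log s_*+\mu\xi_1^++o(\mu).\tag{3.4}$$

For small $\mu>0$ we have $\psi(t_\mu)\in(\pi/2,\pi)$, and by (3.1) this interval is invariant afterwards. Fix such a value $\mu_+$. Then $Y[\mu_+]$ eventually has $p<0$, with $q\to s_*$ and $r\to r_+>s_*$.

**Step 3: the brake.** Let $\ell_2$ be a material vector of $\mathcal H_1$ slightly closer to the stress axis than $\ell_*$. Its limiting angle $\psi_0=\bar\psi(+\infty)$ is slightly less than $\pi/2$.

Consider the flip along $\ell_2$ in the final state of $\mathcal H_1$. In the frame of $\ell_2$, the vector $\ell_*$ is a multiple of $(n,-1)$ with $n$ large. Put $\gamma=(\pi-2\psi_0)/b$. The flip replaces $n$ by $n+\gamma$, returns $z_2$ to its initial value, and changes $z_1$ by $-2r\cos\psi_0/b^2\sim-\gamma z_2$.

Before and after the flip, the value of $s$ in the frame of $\ell_*$ is

$$b\,\frac{(n^2-1)z_2+2nz_1}{n^2+1}.$$

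It changes from $s_*$ to some $s_{**}$. Let $I$ be the integral of $|\sigma|$ for $\ell_*$ during the flip. As $\ell_2\to\ell_*$,

$$\log\frac{s_*}{s_{**}}\sim\frac{2\gamma}n,\qquad I=a\log\frac{1+(n+\gamma)^2}{1+n^2}\sim\frac{2a\gamma}n .$$

Since $a<1$, we can fix $\ell_2$ with $s_*e^{-I}>s_{**}>0$. By (3.4) we can then fix $\mu_-<0$ such that $r_-=r[\mu_-](+\infty)$ satisfies

$$r_-<s_*,\qquad r_-e^{-I}>s_{**}.\tag{3.5}$$

Let $\mathcal H_2$ be the layer $Y[\mu]$ in $\mathcal H_1$ along $\ell_2$, with $\mu>0$ small. By (3.3), the system (3.1) is cooperative for $0<\psi<\pi$. Hence $r>\bar r$ and $\psi>\bar\psi$ there.

Fix $\delta>0$ with $\psi_0+2\delta<\pi/2$. At large times $\frac d{dt}(\psi-\bar\psi)\ge c(\psi-\bar\psi)$, as long as $\psi-\bar\psi\le\delta$. So this difference reaches $\delta$ at a time $t_b$ that is continuous in $\mu$ and tends to infinity as $\mu\downarrow0$.

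Before $t_b$ the difference is at most $Ce^{-c(t_b-t)}$, and $\log(r/\bar r)\le\int_{-\infty}^t|\sigma|(\psi-\bar\psi)$. It follows that, locally uniformly, $\mathcal H_2\to\mathcal H_1$ and $\mathcal H_2(t_b+\cdot)$ tends to the flip above. Trapping and (2.8) then give $p_2\le-c$ eventually, and

$$|A_2(t)|\le Ce^{-c|t|}+Ce^{-c|t-t_b|}.\tag{3.6}$$

Below, $t_1$ is a large fixed number and $o(1)$ refers to $t_b\to\infty$. All constants are independent of $t_b$.

**Step 4: the shear band.** Let $\ell_3$ be the material vector of $\mathcal H_2$ that agrees with $\ell_*$ at $-\infty$. Let $\mathcal H_3$ be the layer $Y[\mu_-]$ along it. By (3.6), $\int|\sigma_3|\le C$.

On $[t_1,t_b-t_1]$, $r_3$ is close to $r_-$ and $s_3$ is close to $s_*$. So $g_3\ge c$ there, by (3.5). Hence $\psi_3(t_b+t_1)\to-\infty$. By continuity, we can let $\mu\downarrow0$ along a sequence for which $\psi_3(t_b+t_1)\in\pi+2\pi\mathbb Z$.

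For $t\ge t_b+t_1$, (3.5) and (3.6) give $\inf r_3\ge\sup|s_3|+c$. Trapping gives $p_3\le-c$ there. By (2.8), the integral of $|g_3|$ outside $[t_1,t_b-t_1]$ is bounded.

**Step 5: the strong layer.** Put

$$\Gamma(t)=\int_{-\infty}^t\frac{g_3}{b|\ell_3|^2},\qquad \Gamma_*=\sup\Gamma+\sqrt{t_b},\qquad \ell_4=\frac{\ell_3^\perp}{|\ell_3|^2}+(\Gamma-\Gamma_*)\ell_3 .$$

By (2.5), $\ell_4$ is a material vector of $\mathcal H_3$. Its line makes an angle $o(1)$ with $\ell_3$. Uniformly in time,

$$s_4=s_3+o(1),\qquad \sigma_4=\sigma_3+o(1),\qquad \sigma_4\le|\sigma_3|+o(1)(g_3)_- .$$

In particular $\int(\sigma_4)_+\le C$.

Let $\mathcal H_4$ be the layer in $\mathcal H_3$ along $\ell_4$ with parameter $\mu_+-\mu_-$. On $(-\infty,t_1]$ it converges to the solution $Y[\mu_+]$ of Step 2.

Choose $s_*<s'<s''<r_+$. On $[t_1,t_b-t_1]$ we have $|s_4|\le s'$, and the integral of $(\sigma_4)_+$ is small. Trapping therefore gives $p_4<0$, $|q_4|\le s'$ and $r_4\ge s''$. Hence

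$$\tfrac d{dt}\log r_4\ge c(\sigma_4)_--(\sigma_4)_+ .$$

On this interval $|\ell_4|$ falls from order $t_b$ to order $\sqrt{t_b}$. So $r_4(t_b-t_1)\to\infty$. Afterwards $s_4$ is bounded and $r_4$ loses at most a fixed factor while $p_4<0$, so trapping continues. Finally, (2.8) gives $A_j\to0$ for $j=1,\dots,4$ in turn. ∎

## 4. Inserting a layer

Using (3.2), fix $\lambda_*\in(1-a,2p_*)$. Then fix $\eta>0$ with $(1-3\eta)\lambda_*\ge1-a$ and $3\eta\le\lambda_*$.

Let $U=(u,S)$ be a smooth solution on $[t_0,T]\subset[-1,1]$. We call it *$N$-regular* if $t_0\le-2/N$, the datum $U(t_0)$ has frequencies at most $N$, and

$$\sup_t\|U\|_{C^2}\le N,\qquad \int\|A\|_\infty\,dt\le\log N,\qquad \sup_t\|A\|_{2}\le1-1/N.$$

Put $m(t)=1+\|A\|_\infty+\|\Pi-Q\|_{BMO}$. A *rate* for $U$ is a step function $\lambda(t)$ such that, everywhere,

$$|z|-Q\le(1-2\eta)\lambda,\qquad \eta|S|\le\lambda,\qquad m\le c_*\lambda.\tag{4.1}$$

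Here $c_*$ is a small constant, determined by the proofs below. Set

$$W(t)=\exp\Big(-\int_t^T\lambda\Big),\qquad \mathcal J(\lambda)=\log\sup\lambda+\sum_{\text{jumps}}\Big(1+\Big|\log\frac{\lambda(t+)}{\lambda(t-)}\Big|\Big).$$

A step function has *class $(N,J)$*, where $J\ge1$, if $\mathcal J(\lambda)\le\log N$ and $\int\lambda\le J\log N$.

In this section $N$ is large depending on $J$, and on a profile $f$ introduced below. Constants $C_k$ may depend on $k,J,f$. **Exponents $C$ never depend on $k$, $J$ or $f$.**

A function is *moderate* if its space-time $C^k$ norm is at most $C_kN^{C(k+1)}$ for every $k$. By interpolation, a moderate function with $L^2$ norm $\delta$ has $C^k$ norm at most $C_kN^{C(k+1)}\delta^{9/10}$.

### 4.1. Two estimates

**Lemma 3.** *If $U$ is $N$-regular and has a rate of class $(N,J)$, then $U$, $\Pi$, the flow $\Phi$ and its inverse are moderate.*

*Proof.* Let $E_k=\rho\|\nabla^ku\|_2^2+\lambda^{-1}\|\nabla^kS\|_2^2$. Separate the top-order terms and apply the Moser product inequality to the others. Between jumps this gives

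$$\dot E_k+\|\nabla^{k+1}u\|_2^2\le C(\lambda+k\|A\|_\infty)E_k+C_kN^2\big(\|u\|_{H^k}^2+\|S\|_{H^{k-1}}^2\big).$$

The jumps cost a total factor $N^C$. The last term is controlled by the energies and dissipations of lower order.

Use the integrating factor that includes the jumps, and note that it decreases with $k$. Induction gives $E_k\le C_kN^{C(k+J)}$. For $k\ge J$ this is the required spatial bound. For $k<J$, interpolate with $\|U\|_2\le CN$.

The equations give the bounds on $\Pi$ and on time derivatives. The flow bounds follow by differentiating $\dot\Phi=u\circ\Phi$, since $\exp\int\|A\|_\infty\le N$. ∎

Let $F=\nabla_X\Phi$, with $\Phi(t_0,X)=X$, and let $P=\Sigma\operatorname{cof}F$. In the labels $X$ the system consists of

$$\rho\ddot\Phi=\operatorname{div}_XP,\qquad \det F=1,\qquad \text{and (2.2) with }A=\dot F(\operatorname{cof}F)^T.\tag{4.2}$$

Let $(w,\varpi,\xi)$ be a variation of $(\Phi,\Pi,S)$, with $\varpi$ of mean zero. Consider the linearization of (4.2), with sources $f_1,f_2,f_3$ in its three equations and with $f_2$ of mean zero.

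For any orthonormal label coordinates and $0<\varepsilon\le1$, write

$$\mathcal Z=R^{-1}(\partial_t,\partial_1,\varepsilon\partial_2).$$

**Lemma 4.** *Assume the hypotheses of Lemma 3.*

*(a) Let $\mathcal D=\|w\|_{H^1}+\|\dot w\|_2+\|\xi\|_2$. If $f_2=\dot f_2=0$ at $t_0$, then*

$$
\begin{aligned}
\sup_t\frac{\mathcal D}W&+\Big\|\frac{\|\nabla\dot w\|_2+\|\varpi\|_2+\|\ddot w\|_{H^{-1}}}{W}\Big\|_{L^2_t}\\
&\le N^C\bigg(\frac{\mathcal D(t_0)}{W(t_0)}+\Big\|\frac{\|f_1\|_{H^{-1}}+\|(f_2,\dot f_2,\ddot f_2,f_3)\|_2}W\Big\|_{L^2_t}\bigg).
\end{aligned}
$$

*(b) Smooth sources vanishing near $t_0$ give a unique smooth solution vanishing near $t_0$. If $R\ge N^C$, then*

$$
\begin{aligned}
\sum_{|\gamma|\le k}&\big\|W^{-1}\mathcal Z^\gamma(w,\nabla w,\nabla\dot w,\varpi,\xi)\big\|_{L^2_{t,X}}\\
&\le C_kR^C\sum_{|\gamma|\le k+2}\big\|W^{-1}\mathcal Z^\gamma(f_1,f_2,f_3)\big\|_{L^2_t(H^{-1}\times L^2\times L^2)}.
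\end{aligned}
$$

*Proof.* The linearized constraint is $\operatorname{div}_X(F^{-1}w)=f_2$. Subtracting $F\nabla\Delta^{-1}f_2$ from $w$ reduces to $f_2=0$.

**(a)** Pass to Eulerian coordinates, at a cost $N^C$. Put $H=\nabla w$, so that $\operatorname{tr}H=0$. The variation of $A$ is

$$A'=\nabla\dot w-AH=\dot H+HA-AH,$$

and the momentum equation reads

$$\rho\ddot w=\operatorname{div}\big(\varpi I+A'+A'^T+[\xi_z]-\Sigma H^T\big)+f_1,\tag{4.3}$$

where $\xi_z$ is the variation of $z$. Write $\xi=\mathcal R(H)S+\zeta$. The term $\dot H$ cancels in the equation for $\zeta$, so

$$\|\dot\zeta\|_2\le Cm(\|\zeta\|_2+\lambda\|H\|_2)+\|f_3\|_2.\tag{4.4}$$

For trace-free matrices $H_j=[d_j]+\frac12\Omega_j\mathsf J$, a direct computation gives

$$\big([i\Omega_1z+2Qd_1]-(\Pi I+[z])H_1^T\big):H_2=B(H_1,H_2)+(Q-\Pi)\operatorname{tr}(H_1H_2),$$

$$B(H_1,H_2)=Q\,H_1:H_2+\Omega_1\Re\big(iz\overline{d_2}\big)+\Omega_2\Re\big(iz\overline{d_1}\big).$$

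The form $B$ is symmetric, as in Hill's theory of rate potentials [11]. It satisfies $B(H,H)\ge(Q-|z|)|H|^2$.

For divergence-free $w$ and $y$, the div-curl theorem [3] and the duality between the Hardy space and $BMO$ give

$$\Big|\int(Q-\Pi)\operatorname{tr}(\nabla w\nabla y)\Big|\le C\|Q-\Pi\|_{BMO}\|\nabla w\|_2\|\nabla y\|_2.$$

Decompose $\dot w=v+\nabla\chi$ with $\operatorname{div}v=0$. Then $\Delta\chi=\operatorname{tr}(HA)$, so $\|\nabla\chi\|_{H^1}\le Cm\|H\|_2$. Let $\mu=(1-\eta)\lambda$, and test (4.3) with $y=v-\mu w$.

The material derivative of $\nabla\chi$ is a gradient minus $A^T\nabla\chi$. Its contribution is therefore at most

$$C\|A\|_2\|\nabla\chi\|_4\|y\|_4\le Cm\|H\|_2\|y\|_{H^1}.$$

Also $\|\nabla y-\dot H+\mu H\|_2\le Cm\|H\|_2$ and $|\dot S|\le Cm\lambda$. Define

$$E_0=\rho\|y\|_2^2+\rho\mu^2\|w\|_2^2+\int\big(B(H,H)+\mu|H|^2\big).$$

By (4.1), $E_0\ge\eta\lambda\|H\|_2^2$. Using the symmetry of $B$, we obtain between jumps

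$$
\begin{aligned}
\tfrac12\dot E_0+\|\nabla y\|_2^2+2\rho\mu\|y\|_2^2\le{}&\mu E_0+Cm\lambda\|H\|_2^2\\
&+C\big(m\|H\|_2+\|\zeta\|_2+\|f_1\|_{H^{-1}}\big)\|y\|_{H^1}.
\end{aligned}
$$

Let $E=E_0+\Lambda\|\zeta\|_2^2/\lambda$. With (4.4) we get

$$\tfrac12\dot E+c\|y\|_{H^1}^2\le\big(\mu+C\lambda/\Lambda+C_\Lambda m\big)E+C_\Lambda\big(\|f_1\|_{H^{-1}}^2+\|f_3\|_2^2\big).$$

Choose $\Lambda$ large and then $c_*$ small. The coefficient of $E$ is then at most $\lambda$. The jumps cost $N^C$, so Gronwall's inequality bounds $\mathcal D$ and $\nabla\dot w$.

Put $\tilde w=F^{-1}w$. The field $F\ddot{\tilde w}$ is divergence-free in Eulerian coordinates. It differs from $\ddot w$ by at most $N^C(|w|+|\dot w|)$. So the gradient part of (4.3) bounds $\varpi$, and then (4.3) bounds $\ddot w$.

**(b)** In the unknowns $\dot w-Aw$ and $\xi-w\cdot\nabla S$, the system is the linearization of (2.1)–(2.2). This is a linear Stokes system coupled to transport equations, and it has a unique smooth solution.

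For the estimate, write the system in labels with the unknown $\tilde w$. The constraint $\operatorname{div}_X\tilde w=0$ commutes with $\mathcal Z$. Each remaining commutator contains a lower-order derivative of a quantity controlled in (a). Its coefficient is a $\mathcal Z$-derivative of a moderate function, and so has $C^1$ norm at most $C_kN^C/R$. For $R$ a large power of $N$, this offsets the factor $N^C$ in (a). Induction on $k$ completes the proof. ∎

### 4.2. The insertion

A *profile* is a real function $f$ on $\mathbb R$ with $\hat f\in C_c^\infty(\mathbb R\setminus\{0\})$ and $|f|\le f(0)=1$.

Profiles with arbitrarily small $BMO$ norm exist. Take $\hat f\ge0$ even and comparable to $(n|\xi|)^{-1}$ on $1\le|\xi|\le e^n$, with smooth cutoffs. Then $\|f\|_{BMO}\le C\|f\|_{\dot H^{1/2}}\le Cn^{-1/2}$.

**Proposition 5.** *Let $U$ be $N$-regular on $[t_0,T]$, with $T>0$ and a rate $\lambda$ of class $(N,J)$. Let $V^0$ be the history of one particle and $\ell$ a material vector. For $|\theta|\le1$, let $V^\theta$ be the layer along $\ell$ with $Y^\theta(t_0)=Y^0(t_0)+\theta Y_*$. Let $W_0(t)=\exp(-\int_t^T\lambda_0)$, where $0\le\lambda_0\le\lambda$. Assume:*

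- *(L1) $|Y^\theta-Y^0|\le\lambda^\sharp$ for some $\lambda^\sharp\ge\lambda$ of class $(N,J)$, and $\int\sup_\theta|q^\theta-q^0|\,dt\le\log N$.*
- *(L2) $|Y_*|\le NW_0(t_0)$. The linearization of (2.4) along each $Y^\theta$ has propagator at most $NW_0(t)/W_0(t')$ from $t'$ to $t\ge t'$.*
- *(L3) $W_0^2\le NW$.*

*Let $f$ be a profile and $N\ge N_0(J,f)$. Then there are an $N^C$-regular solution $U'$ on $[t_0+1/N,T]$ and a smooth function $\vartheta(t,x)\in[-1,1]$, transported by $u'$ and attaining the value $1$, such that*

$$|u'-u|+\big|V'-V-(V^{\vartheta}-V^0)\big|\le N^{-3}W_0(t),\tag{4.5}$$

$$\|\vartheta(t)\|_{BMO}\le C\|f\|_{BMO}+1/N.\tag{4.6}$$

*Here $V$ and $V'$ are the Eulerian fields $(A,S,\Pi)$ of $U$ and $U'$.*

*Proof.* Choose label coordinates centered at the particle, with $\ell(t_0)=e_1$. Choose large constants $C_1,C_2,C_3$ in this order, and set

$$\mathcal B=\{|X|\le N^{-C_1}\},\quad R=N^{C_2},\quad\varepsilon=R^{-C_3},\quad\theta(X)=\chi(N^{C_1}X)f(X_2/\varepsilon).$$

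Here $\chi\in C_c^\infty(B_{1/2})$ and $0\le\chi\le\chi(0)=1$. For a weight $W$ write

$$[y]_{k,W}(X)=\max_{|\gamma|\le k}\sup_t\frac{|\mathcal Z^\gamma y(t,X)|}{W(t)},$$

and write $[y]_k$ when the weight is $1$. Note that $\|[\theta]_k\|_{L^2}\le C_k\varepsilon^{1/2}$.

**Step 1: the local law.** Call $(Fe_1,Pe_2)=(\ell,\Sigma\ell^\perp)$ the *input* and $(Fe_2,Pe_1)$ the *output*.

At each label $X$, add a function $\iota(t)$, vanishing near $t_0$, to the input of $U$. Add $\theta Y_*$ to the initial value of $Y$. Equations (2.4) and (2.5), with $\Gamma(t_0)=0$, then determine a history and an output. They satisfy $\det F=1$, $P=\Sigma\operatorname{cof}F$ and (2.2) exactly. Write the change of output as

$$\mathcal N(\theta,\iota)=\theta\mathcal N_1+\mathcal L\iota+\mathcal Q(\theta,\iota),$$

where $\mathcal Q$ is the remainder after linearization at $(0,0)$. This map acts pointwise in $X$ and loses one time derivative.

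We use it only when $[\iota]_k\le C_kR^{-2}$. On $\mathcal B$, the coefficients of (2.4) differ from those at the center by at most $N^{C-C_1}$. So (L2) persists there, up to a factor $2$, by Gronwall's inequality.

Outside $\mathcal B$ we have $\theta=0$. There (2.9) with $\delta=\eta^2$, together with (4.1), bounds the propagator by $CW(t)/W(t')$. This bound also persists under the perturbation $\iota$.

Differentiating (2.4) shows inductively that every $\mathcal Z$-derivative of positive order of $Y$, $s$ and $\sigma$ is at most $C_kN^{C+C_1}/R$. So, as in Lemma 4(b), differentiating the variational equations costs no further powers of $R$. Duhamel's formula gives the following bounds, with constants $C_kR^C$.

- The first variation preserves the weight $W_0$ on $\mathcal B$, where a variation of $\theta$ counts as having weight $W_0$.
- The first variation in $\iota$ preserves the weight $W$ everywhere.
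- The second variation is forced by a product of first variations. By (L3) and $W\le W_0\le1$, it has weight $W$.

Let $\iota_1$ be supported in $\mathcal B$, with $[\iota_1]_{k,W_0}\le C_k$. Put $\mathsf n=[\theta]_{k+1}+[\iota_1]_{k+1,W_0}$. Taylor's formula gives, pointwise in $X$,

$$[\mathcal Q(\theta,\iota_1)]_{k,W}\le C_kR^C\mathsf n,\tag{4.7}$$

$$
\begin{aligned}
&[\mathcal Q(\theta,\iota_1+\iota)-\mathcal Q(\theta,\iota_1+\iota')]_{k,W}\\
&\qquad\le C_kR^C\big(\mathsf n+[\iota]_{k+1,W}+[\iota']_{k+1,W}\big)[\iota-\iota']_{k+1,W}.
\end{aligned}\tag{4.8}
$$

Let $\chi_0(t)$ be a cutoff at scale $1/N$ that vanishes near $t_0$ and equals $1$ for $t\ge t_1:=t_0+1/N$. We seek changes $(w,P')$ of $(\Phi,P)$ with

$$\rho\ddot w=\operatorname{div}P'.\tag{4.9}$$

Their input $\iota=(\partial_1w,P'e_2)$ and output $o=(\partial_2w,P'e_1)$ should satisfy, approximately,

$$o-\mathcal L\iota=\chi_0\big(\theta\mathcal N_1+\mathcal Q(\theta,\iota)\big).\tag{4.10}$$

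**Step 2: the linear term.** Consider a source $(y_1,y_2)(t,X)\,\mathsf f(X_2/\varepsilon)$, with $y_1,y_2$ supported in $\mathcal B$ and $\hat{\mathsf f}\in C_c^\infty(\mathbb R\setminus\{0\})$. Let $\mathsf f_1,\mathsf f_2$ be the first two Schwartz primitives of $\mathsf f$, evaluated at $X_2/\varepsilon$. Set

$$w=\varepsilon^2\partial_2(y_1\mathsf f_2),\qquad P'e_1=\varepsilon\partial_2(y_2\mathsf f_1),\qquad P'e_2=-\varepsilon\,\partial_1y_2\,\mathsf f_1+\rho\varepsilon^2\ddot y_1\mathsf f_2 .$$

Then (4.9) holds exactly. The quantity $o-\mathcal L\iota$ equals the source plus finitely many sources of the same form. Their amplitudes are smaller by a factor $\varepsilon R^C$, when measured with the weight $W_0$ and the derivatives $R^{-1}\partial_{t,X}$.

Starting from $\chi_0\theta\mathcal N_1$, repeat this $n$ times. The number $n$ will depend only on $J$. We obtain a solution of (4.9), supported in $\mathcal B$, with

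$$o_1-\mathcal L\iota_1=\chi_0\theta\mathcal N_1+O(\varepsilon^{n/2}),\qquad [(w_1,\iota_1)]_{k,W_0}\le C_kR^C\varepsilon .$$

**Step 3: the nonlinear term.** Given $\mathsf h=(\mathsf h_1,\mathsf h_2)$ vanishing near $t_0$, we solve (4.9) with

$$o-\mathcal L\iota=\mathsf h-\mathsf c(t)(Fe_2,0).$$

Here $F$ belongs to $U$, and $\mathsf c(t)$ is the spatial mean of $(Fe_1)^\perp\cdot\mathsf h_1$.

This relation says that $\nabla w-(\mathsf h_1-\mathsf cFe_2)\otimes e_2$ and $P'-\mathsf h_2\otimes e_1$ obey the linearized local law. So the problem is that of Lemma 4. Its sources $f_1$ (a divergence) and $f_3$ are linear in $\mathsf h$ and $\dot{\mathsf h}$. The source $f_2=(Fe_1)^\perp\cdot\mathsf h_1-\mathsf c$ has mean zero.

Write the resulting input as $\mathcal G\mathsf h$. The key identity is

$$\partial_2\iota=\big(\partial_1(\partial_2w),\ \rho\ddot w-\partial_1(P'e_1)\big).$$

It shows that one normal derivative of the input costs no power of $\varepsilon$. Apply Lemma 4(b), and then the one-dimensional Sobolev inequality in each variable. This gives

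$$\big\|[(w,\mathcal G\mathsf h)]_{k,W}\big\|_{L^\infty}\le C_kR^C\big\|[\mathsf h]_{k+C,W}\big\|_{L^2}.\tag{4.11}$$

Define $\iota^{(0)}=0$ and $\iota^{(j+1)}=\mathcal G\big(\chi_0\mathcal Q(\theta,\iota_1+\iota^{(j)})\big)$. Since $\|\mathsf n\|_{L^2}\le C_k\varepsilon^{1/2}$, the bounds (4.7), (4.8) and (4.11) give

$$\big\|[\iota^{(j+1)}-\iota^{(j)}]_{k,W}\big\|_{L^\infty}\le C_{k,j}(R^C\varepsilon^{1/2})^{j+1}.$$

Choose $C_3$ so large that $R^C\varepsilon^{1/4}\le N^{-5}$ for all the exponents $C$ that occur. Stop after $n$ iterations and add the solution of Step 2. Then (4.10) holds up to $O(\varepsilon^{n/4})$ and the term $\mathsf c(t)(Fe_2,0)$.

That term is also small. Let $\tilde\Phi=\Phi+w$. For $t\ge t_1$,

$$\det\nabla\tilde\Phi=1-\mathsf c(t)(1+o(1))+O(N^C\varepsilon^{n/4}).$$

The left side has mean $1$. Hence $\mathsf c=O(N^C\varepsilon^{n/4})$.

**Step 4: the approximate solution.** All functions constructed are moderate, because $R/\varepsilon$ is a fixed power of $N$. The map $\tilde\Phi$ is a local diffeomorphism of degree one, hence a diffeomorphism.

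Transfer the histories to Eulerian coordinates by $\tilde\Phi$, and project the velocity onto divergence-free fields. For any prescribed $B_0$, taking $n$ large gives a moderate $(\tilde U,\tilde\Pi)$ that solves (2.1)–(2.2) on $[t_1,T]$ up to errors $O(N^{-B_0})$.

It satisfies (4.5), with $N^{-4}$ in place of $N^{-3}$ and with $\vartheta=\theta\circ\tilde\Phi^{-1}$. Indeed, $\iota$, $w$, $\dot w$ and the normalization of $\tilde\Pi$ contribute at most $R^C\varepsilon^{1/4}W_0$. Replacing $X\in\mathcal B$ by the center contributes $N^{C-C_1}W_0$. The remaining errors are absorbed for large $B_0$, since $W_0\ge N^{-J}$.

By (L1), (2.6) and the bound on $\|\theta\|_2$, we also have

$$\int\|\nabla\tilde u\|_\infty\,dt\le C\log N,\qquad \|\nabla\tilde u-\nabla u\|_2\le N^{-3}.$$

Next we prove (4.6). The bi-Lipschitz constant of $\tilde\Phi$ is $N^C$, with $C$ independent of $C_3$. So on balls of radius at least $\sqrt\varepsilon$, the mean of $|\vartheta|$ is $O(N^C\sqrt\varepsilon)$.

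On a smaller ball that meets the support, the cutoff $\chi$ is constant up to $N^{-2}$. The Eulerian gradient of $X_2$ there is $(\partial_1\tilde\Phi)^\perp/\det\nabla\tilde\Phi$. It equals the central value $\ell(t)^\perp$ up to a small relative error. Hence $X_2$ maps normalized measure on the ball to a measure bounded by $C$ times normalized measure on an interval. The mean oscillation of $f(X_2/\varepsilon)$ is therefore at most $C\|f\|_{BMO}$.

**Step 5: the exact solution.** Truncate $\tilde U(t_1)$ at frequency $N^C$. Since $\tilde U$ is moderate, this changes it by less than any fixed power of $1/N$. Let $U'$ be the local smooth solution with the truncated data.

Suppose that $\|U'-\tilde U\|_{C^2}+\|\Pi'-\tilde\Pi\|_\infty\le N^{-3}$ on $[t_1,t]$. On that interval $U'$ is $N^C$-regular and has rate $C\lambda^\sharp$. So it is moderate, by Lemma 3.

Compare the Lagrangian variables of $U'$ and $\tilde U$, starting both flows at $t_1$. Their difference solves the linearization about $U'$. The sources are the residual errors and terms that are at least quadratic. In particular $f_2=-\det\nabla w$.

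By spatial interpolation, a fixed number of derivatives of $w$, $\dot w$ and $\xi$ are bounded by $N^C\mathcal D^{9/10}$. The Eulerian equations give the same bound, up to the residual, for the pressure difference and for time derivatives. Lemma 4(a) yields

$$\sup\mathcal D\le N^{CJ}\big(N^{-B_0/2}+\sup\mathcal D^{9/5}\big).$$

For $B_0$ large in terms of $J$, continuity gives $\mathcal D\le N^{-B_0/4}$. This improves the assumed bound, and Lemma 3 continues $U'$ up to $T$.

Finally, let $\vartheta$ be transported by $u'$ from its value at $t_1$. For large $B_0$, this change and the change from $\tilde U$ to $U'$ preserve (4.5) and (4.6). ∎

## 5. The iteration

Let $\beta>0$ be small. Given $M$ and $0<h\le T$, put $\Theta=Mh$ and $N=e^{\beta\Theta}$. Call $[T-h,T]$ the *window*.

A *$\beta$-state* with parameters $(M,h)$ is an $N$-regular solution on $[t_0,T]$ with these properties.

- **(S1)** $(1+\kappa)h\le\beta$. At time $0$, $Q>0$ and $1/N\le\mathfrak d\le M$.
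- **(S2)** Before the window there is a rate $\lambda_{\rm old}$ with $\int\lambda_{\rm old}+\mathcal J(\lambda_{\rm old})\le\log N$.
- **(S3)** In the window, $|z|\le(1+\beta)M$ and $m\le\beta M$.
- **(S4)** Along one particle, $|z|\ge(1-\beta)M$ and $|A|\le\beta/h$ throughout the window.

A $\beta/2$-state is also a $\beta$-state.

**Proposition 6.** *For every small $\beta$ there is $\Theta_0(\beta)$ with the following property. Given a $\beta$-state $U$ with $\Theta\ge\Theta_0(\beta)$, there is a $\beta/2$-state $U'$ with the same $T$, with $\Theta'\ge2\Theta$ and $h'\le h/2$, such that*

$$\sup_{0\le t\le T-h}\|U'-U\|_{C^k}\le e^{-c\Theta}\qquad\text{for }k\le c/\beta.\tag{5.1}$$

*Proof.* Fix the histories of Proposition 2 for $K=\beta^{-3}$. Constants $C$ remain independent of $\beta$, and $o(1)$ refers to $\Theta\to\infty$ with $\beta$ fixed.

Let $t_*=T-\beta h$, and let $M_*$ be the value of $|z(t_*)|$ at the particle in (S4). In *fast units*, time is $M_*(t-t_*)$ and $V,Y$ are divided by $M_*$. The window becomes $[-\Theta_-,\Theta_+]$, where

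$$\Theta_-=(1+O(\beta))\Theta,\qquad \Theta_+=(1+O(\beta))\beta\Theta.$$

In these units $\kappa\le2\beta/\Theta$ and $G=o(1)$. By (2.3), $0<\mathfrak d=o(1)$ in the window. Rotate the model histories so that $\mathcal H_0$ has the same $z$ as the particle at fast time $0$.

We construct $N^C$-regular solutions $U_0=U,U_1,\dots,U_4$. For $j\le3$ they will have the following properties.

- **(a)** The history of one particle of $U_j$ converges to $\mathcal H_j$, locally uniformly in fast units and up to the irrelevant scalar $\Pi$. In the window it satisfies $|A|\le C\beta/\Theta+C_\beta e^{-c|t|}$.
- **(b)** In original units, $|V_j-V|$ is at most $N^Ce^{-p_*\Theta}$ before the window, $C\beta M$ up to time $T-2\beta h$, and $CM$ afterwards.

Both hold for $j=0$. By (b), (S3) and the choice of $\eta$, each of $U_0,\dots,U_3$ has the rate

$$\lambda=2\lambda_{\rm old},\qquad \lambda_*M,\qquad CM\tag{5.2}$$

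on these three intervals respectively. It has class $(N^C,C/\beta)$.

Suppose $U_{j-1}$ is constructed. At its particle, take the material vector that equals $\ell_j$ at fast time $0$. Let $Y^0$ be the ambient solution of (2.4). We work in fast units, with $L$ large depending on $\beta$ and $j$.

**Step 1: the seed.** By (a), $\int_{-\Theta_-}^{-L}(|A|+\kappa)\le C\beta$. Hence $p^0=p_j^-+O(\beta)$ on $[-\Theta_-,-L]$.

By (S2), the linearized flow of (2.4) before the window and its inverse are bounded by $N^C$. Let $Y_*$ be the initial vector that this flow carries to $(0,\varsigma,0)$ at time $-\Theta_-$. If $|\varsigma|\le e^{-p_*\Theta/2}$, then at that time

$$Y^\theta-Y^{\theta'}=(\theta-\theta')\,\varsigma\,\big((0,1,0)+o(1)\big).$$

While $t\le-L$ and both solutions are within $\beta$ of $Y^0$, we have $p\ge p_*/2$ and $|g|+|g'|+|\sigma|\le C\beta$. So (2.7) preserves a fixed cone $|\delta_p|+|\delta_r|\le C|\delta_q|$. In that cone,

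$$\tfrac d{dt}\log|\delta_q|=p^0+O\big(|A|+\kappa+|Y^\theta-Y^0|+|Y^{\theta'}-Y^0|\big).$$

The differences grow exponentially, so the error has integral $O(\beta)$. Therefore

$$|Y^\theta-Y^{\theta'}|(t)\asymp|\theta-\theta'|\,|\varsigma|\exp\int_{-\Theta_-}^tp^0,\tag{5.3}$$

as long as $|\varsigma|\exp\int p^0\le\beta^2$.

Take $L$ so large that the model layer is within $\beta^3$ of its ambient history up to time $-L$. By the intermediate value theorem, choose $\varsigma$ so that $(q^1-q^0)(-L)$ equals its model value. Then

$$|\varsigma|\le N^Ce^{-p_j^-\Theta},\qquad |Y^\theta-Y^0|\le C\beta^2e^{-c|t+L|}\quad\text{on }[-\Theta_-,-L].\tag{5.4}$$

Every subsequential limit of $Y^1$ is one of the unstable solutions of Section 3. By the same cone argument, such a solution is determined by $q(-L)$. So $Y^1\to Y_j$ locally uniformly. By (5.3) and Gronwall's inequality, $\theta\mapsto Y^\theta(L)$ is Lipschitz with a constant $C_\beta$.

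**Step 2: bounds on $[-L,\Theta_+]$.** By (a), (b) and Proposition 2, on this interval $|s|+|\sigma|\le C$ and $\int\sigma_+\le C$. Moreover $\int|\sigma|\le C$ if $j\le3$, and $\int|\sigma|\le C_\beta$ if $j=4$.

By (S1), (5.4) and (2.3), all the layers are admissible, so $|p|\le r$. Thus

$$r^\theta\le C\ \ (j\le3),\qquad r^\theta\le C_\beta\ \ (j=4),\qquad r^2-p^2-q^2=o(1).\tag{5.5}$$

We claim that, also for $j=4$,

$$p^\theta\le C,\qquad |q^\theta|\le C.\tag{5.6}$$

If $p=0$ and $\dot p\ge0$, then (2.4) gives $q^2\le C(|q|+r)$, so $r\le C$. While $p>0$, $r$ grows by at most a factor $C\exp\int\sigma_+$. While $p\le0$, $|q|$ cannot increase beyond $\sup|s|$. This proves (5.6).

**Step 3: insertion.** In original units, take $\lambda_0=0$ before the window and $\lambda_0=p_j^-M$ in it. We verify the hypotheses of Proposition 5, with $N^C$ in place of $N$ and with $J=J(\beta)$.

For (L1), let $\lambda^\sharp$ be (5.2) with last value $C_\beta M$. The bounds (5.4)–(5.6) give both conditions, since $\Theta_+\le2\log N$.

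For (L2), the bound on $Y_*$ follows from (5.4). Before the window the propagator is at most $N^C$. On $[-\Theta_-,-L]$, use (2.9) with $\delta=\beta$. Since $\int|g|\le C\beta$ there, the propagator is at most $C_\beta e^{p_j^-(t-t')+C\beta\Theta}$. On $[-L,\Theta_+]$, (2.9) with $\delta=1$ and (5.6) bound it by $N^C$.

Condition (L3) follows from $2p_j^->\lambda_*$. The other two pieces of (5.2) contribute only $C\log N$ to $\int\lambda$.

Proposition 5 now gives $U_j$. For $j\le3$ we use any fixed profile. Property (b) then follows from (4.5), (5.4) and (5.5).

For (a), take a particle on which $\vartheta=1$. At time $L$ we have $p^1\le-c_0+o(1)$ and $|q^1-q^0|\le\beta$. While $p^1\le-c_0/2$, inequality (2.8) gives

$$|q^1-q^0|\le C\beta/\Theta+C_\beta e^{-ct},\qquad \int_L^t|g^1|\le C\beta.\tag{5.7}$$

By (2.4), $p^1$ then changes by only $O(\beta)$. So (5.7) holds up to $\Theta_+$. Together with (2.6) and (5.4), this proves (a).

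**Step 4: the new state.** Let $j=4$. The Lipschitz constant in Step 1 does not depend on the last profile. So by (4.6) we can choose that profile with

$$\|r^{\vartheta(t,\cdot)}(L)\|_{BMO}\le1.\tag{5.8}$$

Set $U'=U_4$. Let $\theta_*$ maximize $r^\theta(L)$ over the range of $\vartheta$, and put $K'=r^{\theta_*}(L)/(1+a)$. That range contains $1$, so $K'\ge K/3$.

Let $M'=K'M_*$, and let the new window start at fast time $\sqrt\Theta$. Then $\beta h/2\le h'\le\beta h$ and $\Theta'\ge c\beta^{-2}\Theta$. Hence

$$\log N'=\beta\Theta'/2\ge c\Theta/\beta.$$

For small $\beta$, the solution $U'$ is therefore $N'$-regular. Property (S1) follows from (4.5) and (5.4).

For (S2), use the rate $2\lambda_{\rm old}$ before the old window, $CM$ up to fast time $-L$, and $C_\beta M$ up to fast time $\sqrt\Theta$. For this rate, $\int\lambda+\mathcal J(\lambda)\le C\Theta\le\log N'$.

For (S3), note that $\int_L^{\Theta_+}(|\sigma|+\kappa)\le C\beta^2$ when $L$ is large. By (5.5) and (5.6), for $t\ge L$,

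$$r^\theta(t)=(1+O(\beta^2))r^\theta(L)+o(1),\qquad p^\theta=-r^\theta+O(1),\qquad |z^\theta|=\frac{r^\theta}{1+a}+O(1).$$

Combine this with (4.5), (2.6) and (5.8). In fast units we obtain

$$|z'|\le(1+C\beta^2)K'+C,\qquad \|A'\|_\infty+\|\Pi'-Q'\|_{BMO}\le C\beta^2K'+C.$$

Since $K'\ge\beta^{-3}/3$, this is (S3) with $\beta/2$.

For (S4), take a particle on which $\vartheta=\theta_*$. There $|z'|\ge(1-C\beta^2)K'-C$ and $p^{\theta_*}\le-1$. By (2.8), in the new window

$$|A'|\le C\beta/\Theta+C_\beta e^{-c\sqrt\Theta}.$$

In original units this gives $h'|A'|\le C\beta^2+o(1)\le\beta/2$.

It remains to prove (5.1). On $[0,T-h]$ we have $|U'-U|\le N^Ce^{-p_*\Theta}$. By Lemma 3, both solutions have $C^{2k}$ norm at most $C_{k,\beta}e^{C\beta\Theta(k+1)}$. Interpolation gives (5.1). ∎

**Proof of Theorem 1.** Fix a small $\beta$ and set $T=h=\beta/(1+\kappa)$. Consider the spatially constant solution

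$$u=0,\qquad z=Me^{-\kappa t},\qquad Q=G+\big(\sqrt{1+a^2M^2}-G\big)e^{-\kappa t}$$

on $[-2/N,T]$. For large $M$ it is a $\beta$-state with $\Theta\ge\Theta_0(\beta)$.

Apply Proposition 6 repeatedly. After each step, halve $\beta$ if the new $\Theta$ is at least $\Theta_0(\beta/2)$, and otherwise keep it. This produces states $U^{(n)}$ with $\Theta_{n+1}\ge2\Theta_n$, $h_n\to0$ and $\beta_n\to0$.

By (5.1), the states converge in every spatial $C^k$ norm, uniformly on compact subsets of $[0,T)$. The limit is a smooth solution of (1.1) on $[0,T)$.

At time $0$ the first state has $\mathfrak d=1$, and the total change in $U$ is $O(e^{-cMT})$. So the limit is admissible at time $0$, and by (2.3) at all later times.

At $t_n=T-h_n$, (S4) and (5.1) give

$$(T-t_n)\|z(t_n)\|_\infty\ge\Theta_n/2\to\infty .$$

The last assertion of the theorem follows from (5.1), by taking the first $\beta$ small and then $M$ large. ∎

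## References

1. L. Alpöge, T. Buckmaster, M. Coiculescu, *Extending the Córdoba–Martínez-Zoroa IPM blow-up to uniformly space-time smooth forcing*, arXiv:2609.16470.
2. J.-Y. Chemin, N. Masmoudi, *About lifespan of regular solutions of equations related to viscoelastic fluids*, SIAM J. Math. Anal. 33 (2001).
3. R. Coifman, P.-L. Lions, Y. Meyer, S. Semmes, *Compensated compactness and Hardy spaces*, J. Math. Pures Appl. 72 (1993).
4. P. Constantin, M. Kliegl, *Note on global regularity for two-dimensional Oldroyd-B fluids with diffusive stress*, Arch. Ration. Mech. Anal. 206 (2012).
5. D. Córdoba, L. Martínez-Zoroa, *Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source*, arXiv:2410.22920.
6. M. Dai, *Finite-time blowup for 2D unforced IPM*, arXiv:2610.06712.
7. T. Elgindi, F. Rousset, *Global regularity for some Oldroyd-B type models*, Comm. Pure Appl. Math. 68 (2015).
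8. E. Grenier, *On the nonlinear instability of Euler and Prandtl equations*, Comm. Pure Appl. Math. 53 (2000).
9. C. Guillopé, J.-C. Saut, *Existence results for the flow of viscoelastic fluids with a differential constitutive law*, Nonlinear Anal. 15 (1990).
10. C. Guillopé, J.-C. Saut, *Global existence and one-dimensional nonlinear stability of shearing motions of viscoelastic fluids of Oldroyd type*, RAIRO Modél. Math. Anal. Numér. 24 (1990).
11. R. Hill, *A general theory of uniqueness and stability in elastic-plastic solids*, J. Mech. Phys. Solids 6 (1958).
12. X. Hu, D. Wang, *Formation of singularity for compressible viscoelasticity*, arXiv:1109.1332.
13. D. Joseph, M. Renardy, J.-C. Saut, *Hyperbolicity and change of type in the flow of viscoelastic fluids*, Arch. Ration. Mech. Anal. 87 (1985).
14. R. Kupferman, C. Mangoubi, E. Titi, *A Beale–Kato–Majda breakdown criterion for an Oldroyd-B fluid in the creeping flow regime*, arXiv:0709.1455.
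15. Z. Lei, N. Masmoudi, Y. Zhou, *Remarks on the blowup criteria for Oldroyd models*, J. Differential Equations 248 (2010).
16. P.-L. Lions, N. Masmoudi, *Global solutions for some Oldroyd models of non-Newtonian flows*, Chinese Ann. Math. Ser. B 21 (2000).
17. D. Malkus, J. Nohel, B. Plohr, *Analysis of new phenomena in shear flow of non-Newtonian fluids*, SIAM J. Appl. Math. 51 (1991).
18. OpenAI, *Finite time blowup for the Euler equation*, manuscript, 2026.
19. S. Peng, *Pressure quotients and endpoint velocity-clock criteria for non-diffusive viscoelastic flows*, arXiv:2606.25258.
20. N. Wang, S. Boyaval, Y. Hu, *Blowup of solutions for compressible viscoelastic fluid*, arXiv:2509.04924.
21. L. Zhao, B. Guo, H. Huang, *Blow up solutions to a viscoelastic fluid system and a coupled Navier–Stokes/phase-field system in $\mathbb R^2$*, arXiv:1101.2817.
22. F. Zheng, *Finite-time blowup of the IPM equation from smooth initial data without forcing*, arXiv:2610.06544.
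23. R. Zi, *Global solution in critical spaces to the compressible Oldroyd-B model with non-small coupling parameter*, arXiv:1410.7483.
24. R. Zi, D. Fang, T. Zhang, *Global solution to the incompressible Oldroyd-B model in the critical $L^p$ framework: the case of the non-small coupling parameter*, Arch. Ration. Mech. Anal. 213 (2014).
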